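\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\HH{\mathbb H}
\def\A{\mathcal A}
\def\V{\mathcal V}
\def\e{\varepsilon}
\def\f{\varphi}
\def\wh#1{\widehat{#1}}
\def\slm{\mathfrak{sl}_m}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\begin{center}
{\Large Closed geodesics and rigid representations\\[1mm]
of almost maximal volume}
\end{center}
\begin{center}
Claude\\
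Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a hyperbolic $3$-manifold of finite volume. Among the
representations of $\pi_1(M)$ into $\PSL(m,\C)$, the geometric one is the
only one of maximal volume $\frac{m(m^2-1)}6\vol(M)$. We show that for large
$m$ there is a family of further representations just below this maximum,
indexed by geodesic links coloured with dominant weights.

These representations are boundary-unipotent, rigid and, unless the colours
are self-dual, Zariski dense. Up to an error tending to zero, each geodesic
lowers the volume by $\pi$ times its length times the Casimir number of its
colour. Hence the gap in the volume rigidity theorem is at most linear in $m$,
while the maximum is cubic, and the number of rigid Zariski dense
representations grows faster than any polynomial in $m$.
\end{abstract}

\section{Introduction}

Let $M=\Gamma\backslash\HH^3$ be an oriented hyperbolic $3$-manifold of finite
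volume, closed or cusped. Continuing work of Dunfield~\cite{D},
Francaviglia~\cite{F} showed that a representation $\Gamma\to\PSL(2,\C)$ has a
well-defined volume, that this is at most $\vol(M)$, and that only the holonomy
attains the bound. Bucher, Burger and Iozzi~\cite{BBI} extended this to
representations $\rho:\Gamma\to\PSL(m,\C)$, whose volume is defined by means of
the Borel class. They proved that
\begin{equation}\label{e bbi}
|\vol(\rho)|\leq N_m\vol(M),\qquad N_m=\frac{m(m^2-1)}6 .
\end{equation}
Up to conjugation, the maximum is attained only by the {\em geometric}
representation, which is the restriction to $\Gamma$ of the irreducible
representation $\pi_m$ of $\PSL(2,\C)$.

This leaves open what lies below the maximum. The natural class to consider is
that of {\em boundary-unipotent} representations, which send the peripheral
subgroups to unipotent groups (an empty condition if $M$ is closed). For each
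$m$ they have finitely many volumes, which can be computed from an ideal
triangulation when $m$ is small~\cite{GTZ}. The behaviour for large $m$ is
also relevant to complex Chern--Simons theory, where the geometric
representation and its conjugate are taken to be the dominant
ones~\cite{CGK}. The usual ways of producing other representations (sums,
tensor products, induction, composition with $\pi_m$) all lose a volume of
order at least $m^2$, as the estimates of Section~\ref{s rig} show. Zariski
dense representations have been constructed for special manifolds, see for
instance~\cite{ADLM,Le}, but those constructions say nothing on the top of the
range of volumes.

In this paper we construct, for every $M$, rigid representations that lose only
a volume of order $m$. They come from the closed geodesics of $M$.

Fix a union $L=\gamma_1\cup\dots\cup\gamma_k$ of disjoint, simple, oriented
closed geodesics. At least one such geodesic always exists~\cite{AHS}. Let
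$\mathcal L_i$ be the complex length of $\gamma_i$ and $\ell_i$ its real part.
A {\em colouring} $\lambda$ assigns to each $\gamma_i$ a non-increasing vector
$\lambda^i\in\Z^m$. We put $|\lambda|=\sum_{i,a}|\lambda^i_a|$ and
$$
\delta_a=\frac{m+1}2-a,\qquad
b^i_a=\delta_a+\lambda^i_a-\frac1m\sum_{a'}\lambda^i_{a'},\qquad
c_2(\lambda^i)=\sum_a\big((b^i_a)^2-\delta_a^2\big).
$$
Thus $c_2(\lambda^i)$ is the Casimir number of the representation of $\slm$ with
highest weight $\lambda^i$. For $(1,0,\dots,0)$ it equals $m-1/m$. The colouring
is {\em self-dual} if $b^i_a=-b^i_{m+1-a}$ for all $i$ and $a$. All constants,
including those implicit in $O(\cdot)$, depend only on $M$ and $L$.

Section~\ref{s def} contains the definitions. In Sections~\ref{s loc}
and~\ref{s lin} we prove two estimates that are uniform in $m$, and in
Section~\ref{s con} we deduce from them the existence theorem.

\medskip\noindent
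{\bf Theorem \ref{t ex}} {\em There is $c>0$ such that, for every $m$ and every
colouring with $|\lambda|\leq c\,m^{1/4}$, there is a boundary-unipotent
representation $\rho_\lambda:\Gamma\to\PSL(m,\C)$ for which
$\rho_\lambda(\gamma_i)$ has, up to a common root of unity, the eigenvalues
$$\exp\big(\mathcal L_i\,b^i_a+O(|\lambda|/\sqrt m)\big),\qquad a=1,\dots,m.$$
Different colourings give non-conjugate representations.}

\medskip
In Section~\ref{s vol} we compute the volume.

\medskip\noindent
{\bf Theorem \ref{t vol}} {\em We have
$$\vol(\rho_\lambda)=N_m\vol(M)-\pi\sum_i\ell_i\,c_2(\lambda^i)
+O(|\lambda|^2/m).$$}

In Section~\ref{s rig} we call a boundary-unipotent representation {\em rigid}
if all nearby boundary-unipotent representations are conjugate to it, and we
prove:

\medskip\noindent
{\bf Theorem \ref{t rig}} {\em The representation $\rho_\lambda$ is rigid. If
$M$ is closed, then $H^1(M;\Ad\rho_\lambda)=0$.}

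\medskip\noindent
{\bf Theorem \ref{t zar}} {\em Let $m$ be large and $\lambda\neq0$. If $\lambda$
is not self-dual, then $\rho_\lambda(\Gamma)$ is Zariski dense in $\PSL(m,\C)$.
Otherwise its Zariski closure is ${\rm PSp}(m,\C)$ for even $m$ and
${\rm SO}(m,\C)$ for odd $m$.}

\medskip
Section~\ref{s cor} collects consequences. The two largest volumes differ by at
most $\pi\ell m+O(1/m)$, where $\ell$ is the length of any simple closed
geodesic, and there are at least $\exp(c'm^{1/8})$ rigid Zariski dense
representations. We do not prove that the $\rho_\lambda$ account for all the
representations of almost maximal volume.

The idea is to deform the geometric representation on $M\setminus L$ until some
eigenvalues of the meridians have gone once or more around the unit circle, so
that the meridians are trivial again. For $m=2$ this means opening a cone angle
from $2\pi$ to at least $4\pi$. Thurston's Dehn surgery theorem allows it for
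the cores of long fillings, but in general it is beyond the local deformation
theory of~\cite{HK,MP2}. Our main observation is that for large $m$ the
deformation is {\em small} outside a fixed tube around $L$. On the boundary of
the tube the logarithm of the meridian is far from being a normal matrix, and a
perturbation of norm $O(m^{-1/2})$ moves its top eigenvalue by~$1$.

The instability of eigenvalues of non-normal matrices is a classical
theme~\cite{TE}, and we take our perturbations in Kostant's slice~\cite{K}.
The local model is that of an oper with a regular singularity and trivial
monodromy. Such singularities, labelled by dominant weights and placed along
knots, appear in the work of Gaiotto and Witten~\cite{GW}.

\section{General definitions}\label{s def}

We regard $\mathfrak{sl}_2$ as a subalgebra of $\slm$ through $\pi_m$, and give
$\C^m$ an ${\rm SU}(2)$-invariant Hermitian product. Let $Z,E_+,E_-$ be a basis
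of $\mathfrak{sl}_2$ with
$$[Z,E_\pm]=\pm E_\pm,\qquad [E_+,E_-]=2Z,\qquad Z^*=Z,\qquad E_+^*=E_- .$$
We write $|x|=(\tr x^*x)^{1/2}$ for the Hilbert--Schmidt norm of a matrix and
$\|x\|_1$ for its trace norm. There is an orthogonal decomposition
$\mathfrak{gl}_m=V_0\oplus\dots\oplus V_{m-1}$, where $V_j$ is the irreducible
$\mathfrak{sl}_2$-module of dimension $2j+1$ with lowest weight vector $E_-^j$.
As a Hermitian module, $V_j$ is independent of $m$. The component of $x$ in
$V_j$ is denoted by $x_j$.

\subsection*{Volume}
The Borel class $\beta$ is the continuous cohomology class of $\PSL(m,\C)$ given
by the invariant form $\omega=\frac23\im\tr(\f\wedge\f\wedge\f)$ on the
symmetric space $Y$, where $\f$ is the Hermitian part of $g^{-1}dg$. If $M$ is
closed, $\vol(\rho)=\langle\rho^*\beta,[M]\rangle$. If $M$ has cusps, one uses
the bounded version of $\beta$, whose pull-back is canonically a relative class
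because the peripheral subgroups are amenable~\cite{BBI}.

\begin{lemma}\label{l vol}
Let $\rho$ be boundary-unipotent.
\begin{enumerate}
\item[(a)] If $\rho(\Gamma)$ lies in a connected reductive or parabolic subgroup
$\mathbf H$, then there is a class $[\rho]$ in the third rational homology of
the discrete group $\mathbf H$ such that
$\vol(\pi\circ\rho)=\langle\pi^*\beta,[\rho]\rangle$ for all algebraic
homomorphisms $\pi:\mathbf H\to\PSL(n,\C)$.
\item[(b)] If $f:\HH^3\to Y$ is Lipschitz and $\rho$-equivariant, then
$\vol(\rho)=\int_Mf^*\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the cusped case needs an argument. The image of a peripheral subgroup lies
in the unipotent radical of a Borel subgroup $\mathbf B$ of $\mathbf H$. As
discrete groups, $\mathbf B$ and its quotient torus have the same rational
homology, since a suitable copy of $\Q^*$ in the torus acts with positive
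weights on the reduced homology of the radical. So each boundary torus bounds a
rational chain in the classifying space of the corresponding $\mathbf B$.
Adding these chains to a compact core of $M$ defines $[\rho]$. Since
$\mathbf B$ is amenable, the relative bounded class takes the same value on the
core as $\pi^*\beta$ on $[\rho]$. This gives (a).

For (b) take $\mathbf H=\PSL(m,\C)$. Identify $Y$ with the group of triangular
matrices with positive diagonal. The cohomology of its Lie algebra restricts
isomorphically to the diagonal, on which $\omega$ vanishes. After averaging
over the compact torus we get $\omega=d\tau$ with $\tau$ invariant under
$\mathbf B$, hence bounded. The cross-sections of a cusp have area tending to
zero. By Stokes' theorem, $\omega$ therefore has the same integral over the
cusp as over the chain that replaces it.
\end{proof}

\subsection*{Tubes and cusps}
Let $D$ be the flat connection of the geometric representation. Its adjoint
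bundle is $\V=\V_1\oplus\dots\oplus\V_{m-1}$, where $\V_j$ has fibre $V_j$. It
carries the Hermitian metric coming from the map $\HH^3\to Y$ induced by
$\pi_m$.

Choose $R>0$ so that the $2R$-neighbourhoods of the $\gamma_i$ are disjoint
embedded tubes. Put $H=\frac12(E_++E_-)$ for a tube and $H=\frac12E_+$ for a
cusp. Let $o\in\HH^3$ be the point fixed by ${\rm SU}(2)$. After a conjugation,
a tube or cusp consists of the points
$$e^{wH}e^{-rZ}\cdot o,\qquad w=t+i\theta\in\C/\Lambda .$$
For a tube, $0\leq r<2R$ and $\Lambda=\mathcal L_i\Z+2\pi i\Z$. For a cusp,
$-\infty<r<2R$, and we scale the lattice $\Lambda$ so that all these sets are
embedded and disjoint. Away from $L$, the frame $e^{wH}e^{-rZ}$ trivializes
$\V$ isometrically, and in this frame
\begin{equation}\label{e D}
D=d+\ad(H_r)\,dw-\ad(Z)\,dr,\qquad H_r=e^{rZ}He^{-rZ}.
\end{equation}
So $H_r=\frac12(e^rE_++e^{-r}E_-)$ on a tube, with eigenvalues $\delta_a$, and
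$H_r=\frac12e^rE_+$ on a cusp. The length of $\partial_\theta$ is $\sinh r$ and
$e^r/2$ respectively. Computing $\omega$ from~(\ref{e D}) shows that
$dt\wedge d\theta\wedge dr$ is the orientation for which the geometric
representation has positive volume.

Let $N$ be the union of the regions $r<R$. Let $X=M\setminus N$, which is
compact, and $T=\partial X$. For $v\in\slm$ let
$v^\natural=e^{(r-R)\ad Z}v$. This section is parallel in the radial
direction, and $Dv^\natural=[H_R,v]^\natural dw$.

\begin{defi}
A form on a component of $N\setminus L$ is {\em constant} if it is a
combination of $1,dt,d\theta,d\theta\wedge dt$ with coefficients of the form
$v^\natural$. We denote by $\A^n_j$ the space of $\V_j$-valued $n$-forms
$\alpha$ on $M\setminus L$ that are constant on $N\setminus L$ and such that
$\alpha$ and its distributional differential $D\alpha$ are locally bounded.
The value at $r=R$ of the constant part is the {\em boundary value} $\alpha_T$.
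We set $\A^n=\bigoplus_{j\geq1}\A^n_j$ and
$$|\alpha|_\infty=\operatorname*{ess\,sup}_X|\alpha|+|\alpha_T|,\qquad
\|\alpha\|=\sum_j(2j+1)\,|\alpha_j|_\infty .$$
\end{defi}

To lighten the notation we write boundary values as if $T$ were connected.
Operations on them are performed on each component.

The spaces $\A^n$ are closed under $D$ and brackets, and the Leibniz rule holds.
The bracket $[V_j,V_k]$ lies in the sum of the $V_l$ with
$|j-k|\leq l\leq j+k$, and over this range $\sum(2l+1)=(2j+1)(2k+1)$. Hence
\begin{equation}\label{e alg}
\|[\alpha,\alpha']\|\leq C\|\alpha\|\,\|\alpha'\| .
\end{equation}
The same holds for matrices, with $\|x\|=\sum(2j+1)|x_j|$. Here and below, $C$
is a constant independent of $m$, $j$ and $\lambda$.

\section{The local model}\label{s loc}

We show here that the spectrum of $H_R$ can be changed by integers through a
very small perturbation. The tool is the following lemma, in which the gain of
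$j^{-1/2}$ is essential.

\begin{lemma}\label{l split}
Let $j\geq1$. We have $V_j=[H_r,V_j]\oplus\C E_-^j$, with $r>0$ in the case of a
tube. Let $S_r$ be the projection on the second summand. There is a linear map
$U_r:V_j\to V_j$ such that
$$f=[H_r,U_rf]+S_rf,\qquad |S_rf|\leq\kappa(r)|f|,\qquad
|U_rf|\leq2e^{-r}\kappa(r)\,j^{-1/2}|f| .$$
Here $\kappa(r)=1$ for a cusp, and
$\kappa(r)=\sum_{n\geq0}\sqrt{2n+1}\,e^{-2nr}$ for a tube, which is
$O(r^{-3/2})$ as $r\to0$. Moreover
\begin{equation}\label{e S}
S_R\circ e^{(R-r)\ad Z}=e^{-j(R-r)}S_r .
\end{equation}
\end{lemma}

\begin{proof}
Take an orthonormal basis $v_{-j},\dots,v_j$ of $V_j$ with
$$[E_+,v_k]=c_kv_{k+1},\qquad [E_-,v_{k+1}]=c_kv_k,\qquad
c_k^2=(j-k)(j+k+1).$$
Let $\Pi$ be the orthogonal projection on $\C v_{-j}=\C E_-^j$. Define
$Iv_{-j}=0$ and $Iv_k=v_{k-1}/c_{k-1}$ for $k>-j$. Then $I$ has norm at most
$(2j)^{-1/2}$ and $\ad(E_+)I=1-\Pi$. For a cusp we can take $S_r=\Pi$ and
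$U_r=2e^{-r}I$.

For a tube consider $\Theta=\ad(E_-)I$. It kills $v_{-j}$ and $v_{-j+1}$, and
sends any other $v_k$ to $(c_{k-2}/c_{k-1})v_{k-2}$. We have
$c_{k-2}^2/c_{k-1}^2\leq(j-k+2)/(j-k+1)$, so the square of the norm of
$\Theta^n$ is at most
$$\prod_{l=0}^{n-1}\frac{2l+2}{2l+1}\leq2n+1 .$$
Therefore $g=(1+e^{-2r}\Theta)^{-1}f$ satisfies $|g|\leq\kappa(r)|f|$. With
$U_rf=2e^{-r}Ig$ we get
$$[H_r,U_rf]=(1-\Pi+e^{-2r}\Theta)g=f-\Pi g .$$
The sum in the statement is direct because $\ad H_r$ has a kernel in $V_j$, and
so $S_rf=\Pi g$.

Finally, $e^{(R-r)\ad Z}$ carries $[H_r,V_j]$ to $[H_R,V_j]$ and multiplies
$E_-^j$ by $e^{-j(R-r)}$. This gives~(\ref{e S}).
\end{proof}

\begin{lemma}\label{l trace}
Every $y\in\mathfrak{gl}_m$ satisfies $|y_j|\leq\sqrt{(2j+1)/m}\;\|y\|_1$.
\end{lemma}

\begin{proof}
If $(x_l)$ is an orthonormal basis of $V_j$, then $\sum x_l^*x_l$ commutes with
${\rm SU}(2)$ and has trace $2j+1$. So it is the scalar $(2j+1)/m$. Hence each
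unit vector $x\in V_j$ has operator norm at most $\sqrt{(2j+1)/m}$. Use this to
bound $\tr(x^*y)$.
\end{proof}

\begin{prop}\label{p model}
There is $c>0$ with the following property. If $|\lambda|\leq c\,m^{1/4}$, then
for the tube around $\gamma_i$ there is $s\in\bigoplus_{j\geq1}\C E_-^j$ such
that $B=H_R+s$ has eigenvalues $b^i_1,\dots,b^i_m$ and
$$\sum_jj^2|s_j|\leq C|\lambda|/\sqrt m .$$
If $\lambda$ is self-dual, then $s_j=0$ for all even $j$.
\end{prop}

\begin{proof}
We work first at the radius $r=R/2$. Extend $U=U_r$ and $S=S_r$ to
$\mathfrak{gl}_m$, letting them be $0$ and $1$ on $V_0$. Then
$|Sf|\leq C\|f\|_1$. Using Lemma~\ref{l trace} for $j\leq\sqrt m$, and
$\sum|f_j|^2\leq\|f\|_1^2$ for the other terms, we find
$$|Uf|^2\leq C\sum_{j\geq1}\frac{|f_j|^2}j\leq Cm^{-1/2}\|f\|_1^2 .$$

Choose an orthonormal basis of $\C^m$ in which $H_r$ is triangular with
diagonal $\delta$. Let $p$ be the diagonal matrix with entries $\lambda^i$ in
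this basis. Then $H_r+p$ has eigenvalues $\delta_a+\lambda^i_a$, and
$\|p\|_1\leq|\lambda|$. Since $\|xy\|_1\leq|x||y|$, for small $c$ the map
$$f\longmapsto p+(Uf)\,p-(Sf)(Uf)$$
is a contraction of the ball $\|f\|_1\leq2|\lambda|$. Let $f$ be its fixed
point, $u=Uf$ and $s'=Sf$. Then $|u|<1$, and the equation
$[H_r,u]+s'=p+up-s'u$ reads
$$(1+u)(H_r+p)=(H_r+s')(1+u).$$
So $H_r+s'$ is conjugate to $H_r+p$. Now conjugate by $e^{(R-r)Z}$ and subtract
the scalar $s'_0$. We obtain $H_R+s$ with the required eigenvalues, where
$s_j=e^{-jR/2}s'_j$. By Lemma~\ref{l trace},
$|s_j|\leq Ce^{-jR/2}\sqrt{j/m}\,|\lambda|$, and the estimate follows.

Write $s=\sum t_jE_-^j$. By comparing weights, $\tr B^{j+1}$ is a non-zero
multiple of $t_j$ plus a polynomial in $t_1,\dots,t_{j-1}$. So $s$ is determined
by the spectrum of $B$. Let $x^\dagger$ be the transpose of $x$ for the
$\mathfrak{sl}_2$-invariant bilinear form on $\C^m$. The involution
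$x\mapsto-x^\dagger$ acts on $V_j$ by $(-1)^{j+1}$ and changes the signs of the
eigenvalues. If $\lambda$ is self-dual it must therefore fix $s$.
\end{proof}

\section{The linear problem}\label{s lin}

In this section we fix $j\geq1$ and solve $D\alpha=\Phi$ in $\A_j$, up to the
natural obstructions, by a form whose boundary value has no $d\theta$-component.

Let $\Delta=DD^*+D^*D$ act on $\V_j$-valued forms on the whole of $M$. By the
Matsushima--Murakami formula and Raghunathan's positivity theorem, $\Delta$ is
bounded below by a positive constant on square-integrable forms of any degree
(see~\cite{MP1}). So $G=D^*\Delta^{-1}$ is defined, and $DG+GD=1$. Let $\mu$ be
the function equal to $e^{R-r}$ on the cusps of $N$ and to $1$ elsewhere.

\begin{lemma}\label{l green}
If $\alpha$ is bounded and supported in $X$, then $G\alpha$ is continuous and
$|G\alpha|\leq Cj^{-1}\mu\sup|\alpha|$.
\end{lemma}

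\begin{proof}
Normalize $\sup|\alpha|=1$ and let $u=\Delta^{-1}\alpha$. By interior elliptic
estimates $u$ is $C^1$, and $|u|+|\nabla u|$ at a point is controlled by
$\sup|\alpha|$ and the $L^2$-norm of $u$ on a unit ball of $\HH^3$. Such a ball
projects to $M$ with multiplicity at most $C\mu^2$. This proves the lemma for
each fixed $j$, so we may assume that $j$ is large.

Write $D=\nabla+\f$, with $\nabla$ unitary and $\f$ Hermitian. The form $\f$ is
parallel. In an orthonormal frame its components are the three standard
generators of $\mathfrak{sl}_2$ acting on $V_j$. They have norm $j$ and their
squares add up to $j(j+1)$. Their commutators and the curvature of $\nabla$ have
norm $O(j)$. The first order cross terms in $\Delta$ cancel, so
$$\Delta=\nabla^*\nabla+j(j+1)+\mathcal R,$$
where $\mathcal R$ is an endomorphism of norm $O(j)$. By Kato's inequality,
$(d^*d+j^2/2)|u|\leq1$ weakly. Testing against $(|u|-2j^{-2})_+$ gives
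$|u|\leq2j^{-2}$. Hence $|\nabla^*\nabla u|\leq C$, and $\nabla u$ is bounded by
the interior estimates.

On a ball of radius $1/j$ in $\HH^3$, use the radial gauge. The connection form
of $\nabla$ is the image of a fixed $\mathfrak{su}(2)$-valued form vanishing at
the centre. So it is $O(1)$, and its derivatives are $O(j)$. The scalar
Laplacian of the component of $u$ along any unit vector is then at most
$C(1+\sup|\nabla u|)$. The gradient estimate for Poisson's equation gives
$$\sup|\nabla u|\leq Cj\sup|u|+Cj^{-1}(1+\sup|\nabla u|).$$
For large $j$ we get $|\nabla u|\leq C/j$, and so
$|D^*u|\leq C(|\nabla u|+j|u|)\leq C/j$.
\end{proof}

From now on $U=U_R$ and $S=S_R$.

\begin{prop}\label{p lin}
There is a linear map $h:\A^2_j\to\A^1_j$ with the following properties. The
boundary value of $h\Phi$ has no $d\theta$-component and, if
$\Phi_T=if\,d\theta\wedge dt$, then
$$|h\Phi|_\infty\leq C|\Phi|_\infty,\qquad
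|\Phi-Dh\Phi|_\infty\leq C\big(|D\Phi|_\infty+|Sf|\big).$$
\end{prop}

\begin{proof}
Set $\eta=|D\Phi|_\infty+|Sf|$. Choose a cut-off function $\zeta(r)$ equal to
$1$ for $r\leq R$ and to $0$ for $r\geq R+R/2j$, with $|\zeta'|\leq Cj$. For
$v\in V_j$ put $\wh v=\zeta v^\natural\in\A^0_j$. Since $\ad Z$ has norm $j$,
\begin{equation}\label{e hat}
|\wh v|_\infty\leq C|v|,\qquad |D\wh v|_\infty\leq Cj|v| .
\end{equation}

\smallskip\noindent{\em Step 1: solving on $M$.}
Let $q=Uf$ and $\sigma=Sf$. The form
$$\Phi'=\Phi-D(\wh q\,dt)-i\wh\sigma\,d\theta\wedge dt$$
vanishes on $N\setminus L$, so it is a form on $M$ supported in $X$. By
Lemma~\ref{l split} and~(\ref{e hat}), $|\Phi'|\leq Cj^{1/2}|\Phi|_\infty$ and
$|D\Phi'|\leq Cj\eta$. The continuous forms $\xi=G\Phi'$ and $\nu=GD\Phi'$
satisfy
\begin{equation}\label{e xi}
D\xi=\Phi'-\nu,\qquad |\xi|\leq Cj^{-1/2}\mu\,|\Phi|_\infty,\qquad
|\nu|\leq C\mu\eta .
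\end{equation}

\smallskip\noindent{\em Step 2: making the solution constant on $N$.}
The torus $\C/\Lambda$ acts isometrically by translation in $w$. Let
$\overline\alpha$ be the average of a form $\alpha$ under this action, and let
$\iota$ be the contraction with $\partial/\partial\overline w$. The connection
form in~(\ref{e D}) has no $d\overline w$-component, so
$D\iota+\iota D=\partial/\partial\overline w$ for every $j$. Let
$k\in L^1(\C/\Lambda)$ be the kernel of mean zero that inverts
$\partial/\partial\overline w$ on functions of mean zero, and put
$K\alpha=\iota(k*\alpha)$. Then
$$(DK+KD)\alpha=\alpha-\overline\alpha .$$
The operator $K$ kills invariant forms. On $R/2<r<2R$ it is bounded in the
supremum norm, independently of $j$.

Let $\chi(r)$ have support in $(R/2,2R)$ and be equal to $1$ near $R$. The
operator
$$P\alpha=\alpha-D(\chi K\alpha)-\chi KD\alpha
=\alpha-\chi(\alpha-\overline\alpha)-d\chi\wedge K\alpha$$
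commutes with $D$ by the first expression, and is bounded by the second. Put
$\xi_1=P\xi+\chi K\Phi'$. Then
$$D\xi_1=\Phi'-\chi KD\Phi'-P\nu .$$
Since $\Phi-\Phi'$ is invariant, $K\Phi'=K\Phi$ and $KD\Phi'=KD\Phi$. So on $X$
we have $|\xi_1|\leq C|\Phi|_\infty$ and $|D\xi_1-\Phi'|\leq C\eta$.

On $N\setminus L$ write
$\overline\xi=n(r)\,dr+p(r)\,d\theta+q_1(r)\,dt$. For $r$ slightly less than $R$
we have $\xi_1=\overline\xi$. Define $\xi_2$ to be $\xi_1$ on $X$ and
$p(R)^\natural d\theta+q_1(R)^\natural dt$ on $N\setminus L$. The tangential
components agree along $T$, so $D\xi_2$ has no singular part and
$\xi_2\in\A^1_j$. The boundary value of $D\xi_2$ is
$[H_R,iq_1(R)-p(R)]\,d\theta\wedge dt$. This is the tangential component at
$r=R$ of $D\overline\xi=-\overline\nu$. Hence
$$|\xi_2|_\infty\leq C|\Phi|_\infty,\qquad |D\xi_2-\Phi'|_\infty\leq C\eta .$$

\smallskip\noindent{\em Step 3: removing the $d\theta$-component.}
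On $N\setminus L$, the $dr\wedge d\theta$-component of
$D\overline\xi=-\overline\nu$ reads
$$p'-[Z,p]=i[H_r,n]-\overline\nu(\partial_r,\partial_\theta).$$
Apply $S\circ e^{(R-r)\ad Z}$. By~(\ref{e S}) the commutator with $H_r$
disappears, and we get
$$\frac d{dr}\Big(e^{-j(R-r)}S_r\,p(r)\Big)
=-e^{-j(R-r)}S_r\,\overline\nu(\partial_r,\partial_\theta).$$
The expression in parentheses is $Se^{(R-r)\ad Z}p(r)$. In a tube it tends to
zero as $r\to0$, because $p(r)\to0$. In a cusp it tends to zero as
$r\to-\infty$, because $p$ is bounded by~(\ref{e xi}). The right-hand side is at
most $C\eta\,e^{-j(R-r)}r^{-1/2}$ in a tube and at most $C\eta\,e^{-j(R-r)}$ in
a cusp. Integrating, we find that $\sigma'=Sp(R)$ satisfies
$|\sigma'|\leq C\eta/j$. Also $|\sigma'|\leq C|\Phi|_\infty$ by~(\ref{e xi}).

Let $u=Up(R)$. By Lemma~\ref{l split} and~(\ref{e xi}),
$|u|\leq Cj^{-1}|\Phi|_\infty$. We define
$$h\Phi=\wh q\,dt+\xi_2+iD\wh u-\wh{\sigma'}\,d\theta .$$
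The $d\theta$-component of its boundary value is $p(R)-[H_R,u]-\sigma'=0$.
By~(\ref{e hat}), $|h\Phi|_\infty\leq C|\Phi|_\infty$. Finally
$$\Phi-Dh\Phi=i\wh\sigma\,d\theta\wedge dt+(\Phi'-D\xi_2)
+D\wh{\sigma'}\wedge d\theta ,$$
and each of the three terms is at most $C\eta$.
\end{proof}

\section{Construction of the representations}\label{s con}

We extend $h$, $U$, $S$ and $v\mapsto\wh v$ to the sum over $j$. Let $\lambda$ be
a colouring with $|\lambda|\leq c\,m^{1/4}$ and put $\e=|\lambda|/\sqrt m$. By
reducing $c$ we can make $\e$ as small as we wish. On each tube let $s$ and
$B=H_R+s$ be given by Proposition~\ref{p model}. On each cusp let $s=0$ and
$B=H_R$.

\begin{lemma}\label{l key}
Let $a\in\A^1$ and $\Phi\in\A^2$. Suppose that $D\Phi+[a,\Phi]=0$ and that
$\Phi_T=if\,d\theta\wedge dt$ with $f\in[B,\slm]$. Then
$$\|\Phi-Dh\Phi-[a,h\Phi]\|\leq C(\e+\|a\|)\,\|\Phi\| .$$
\end{lemma}

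\begin{proof}
By Proposition~\ref{p lin} and~(\ref{e alg}), it is enough to prove
$\|Sf\|\leq C\e\|f\|$. The operator
$$g\longmapsto[B,Ug]+Sg=g+[s,Ug]$$
is within $C\e$ of the identity, so it is invertible. In particular $\slm$ is
the sum of $[B,\slm]$ and of the image of $S$. The first space has codimension
at least $m-1$ and the second has dimension $m-1$, so the sum is direct. Write
$f=[B,Ug]+Sg$. Since $f\in[B,\slm]$, we get $Sg=0$. Therefore
$\|Sf\|=\|S(f-g)\|\leq C\e\|f\|$.
\end{proof}

\begin{prop}\label{p flat}
There is $a\in\A^1$ with $\|a\|\leq C\e$ such that $Da+a\wedge a=0$ and
$a_T=s\,dw+Q\,dt$, where $[B,Q]=0$. If $\lambda$ is self-dual, then $a_j=0$ for
all even $j$.
\end{prop}

\begin{proof}
Let $a$ be any element of $\A^1$ with boundary value of the form
$s\,dw+Q\,dt$. Its curvature $\Phi(a)=Da+a\wedge a$ lies in $\A^2$, satisfies
the Bianchi identity, and has boundary value $i[B,Q]\,d\theta\wedge dt$. So
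Lemma~\ref{l key} applies to it.

Start from $a^{(0)}=\wh s\,dw$. By Proposition~\ref{p model} and~(\ref{e hat}),
both $\|a^{(0)}\|$ and $\|\Phi(a^{(0)})\|$ are at most $C\e$. Define
$$\Phi^{(n)}=\Phi(a^{(n)}),\qquad a^{(n+1)}=a^{(n)}-h\Phi^{(n)} .$$
This keeps the form of the boundary value. We have
$$\Phi^{(n+1)}=\Phi^{(n)}-Dh\Phi^{(n)}-[a^{(n)},h\Phi^{(n)}]
+h\Phi^{(n)}\wedge h\Phi^{(n)},$$
and so
$\|\Phi^{(n+1)}\|\leq C(\e+\|a^{(n)}\|+\|\Phi^{(n)}\|)\,\|\Phi^{(n)}\|$. For
small $\e$, induction shows that $\|\Phi^{(n)}\|$ is at least halved at each
step and that $\|a^{(n)}\|$ stays below a fixed multiple of $\e$. The $a^{(n)}$
converge locally uniformly on $M\setminus L$. The limit is flat in the sense of
distributions, and flatness on $N\setminus L$ means $[B,Q]=0$.

The $V_j$ with odd $j$ form a Lie subalgebra, and $h$ preserves each $\A_j$.
With Proposition~\ref{p model}, this gives the last assertion.
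\end{proof}

\begin{teo}\label{t ex}
There is $c>0$ such that, for every $m$ and every colouring with
$|\lambda|\leq c\,m^{1/4}$, there is a boundary-unipotent representation
$\rho_\lambda:\Gamma\to\PSL(m,\C)$ for which $\rho_\lambda(\gamma_i)$ has, up
to a common root of unity, the eigenvalues
$\exp(\mathcal L_ib^i_a+O(|\lambda|/\sqrt m))$. Different colourings give
non-conjugate representations.
\end{teo}

\begin{proof}
A flat connection with locally bounded coefficients has Lipschitz local parallel
frames~\cite{Ma}. So $A=D+a$ has a holonomy
$\pi_1(M\setminus L)\to\PSL(m,\C)$. On $N\setminus L$ use the frame
$e^{wH}e^{-RZ}$, in which the sections $v^\natural$ are constant. There
\begin{equation}\label{e A}
D=d+H_R\,dw,\qquad A=d+B\,dw+Q\,dt .
\end{equation}

On a tube the meridian has holonomy $\exp(2\pi iB)$. The eigenvalues $b^i_a$ of
$B$ are distinct and differ by integers, so this matrix is scalar. Hence the
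flat bundle extends over $L$, and its holonomy is a representation
$\rho_\lambda$ of $\Gamma$. The image of $\gamma_i$ is conjugate to
$\exp(\mathcal L_iB+\ell_iQ)$. Since $Q$ commutes with $B$ and $|Q|\leq C\e$, the
eigenvalues are as stated.

On a cusp $B$ is a multiple of $E_+$. The traceless matrix $Q$ commutes with it,
so it is a combination of the $E_+^j$ with $j\geq1$. Thus the peripheral
holonomy is unipotent.

The logarithms of the moduli of the eigenvalues of $\rho_\lambda(\gamma_i)$ have
consecutive differences $\ell_i(1+\lambda^i_a-\lambda^i_{a+1})+O(\e)$. For small
$c$ these determine the integer vector $\lambda^i$ up to an additive constant,
and the bound on $|\lambda|$ determines the constant.
\end{proof}

\section{Volume of the representations}\label{s vol}

Let $A$ be a connection, not necessarily flat, on a $\PSL(m,\C)$-bundle over a
closed oriented $3$-manifold. A reduction to ${\rm PU}(m)$ splits it as
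$A=\nabla+\f$. Put
$$V(A)=-\im\int\tr\Big(\f\wedge F_\nabla+\frac13\,\f\wedge\f\wedge\f\Big).$$
This is $-\frac12$ times the imaginary part of the Chern--Simons functional. It
does not depend on the reduction, and
\begin{equation}\label{e cs}
V(A+\alpha)-V(A)=-\im\int\tr\Big(\alpha\wedge F_A+\frac12\,\alpha\wedge
d_A\alpha+\frac13\,\alpha\wedge\alpha\wedge\alpha\Big).
\end{equation}
The integrands of the two sides differ by the differential of a quadratic
expression in $\alpha$ and $\f$. So~(\ref{e cs}) also holds on $M$, for a fixed
reduction, when all the forms involved are bounded. If $A$ is flat, then
$F_\nabla=-\f\wedge\f$, and the integrand of $V(A)$ is the pull-back of $\omega$
by the equivariant map corresponding to the reduction.

\begin{teo}\label{t vol}
We have
$$\vol(\rho_\lambda)=N_m\vol(M)-\pi\sum_i\ell_i\,c_2(\lambda^i)
+O(|\lambda|^2/m).$$
\end{teo}

\begin{proof}
Let $A=D+a$, extended over $L$. Keep the original reduction outside smaller
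tubes, and extend it inside them. On a cusp, $a=Q^\natural dt$ is bounded,
because $Q$ is a combination of the $E_+^j$ with $j\geq1$. So the reduction
gives a Lipschitz equivariant map. By Lemma~\ref{l vol}(b),
$V(A)=\vol(\rho_\lambda)$. Similarly $V(D)=N_m\vol(M)$.

We compare both connections with a third one. Let $\psi(r)$ be $0$ near $0$ and
$1$ near $R$. On the original bundle let $A'=D+\alpha$, where $\alpha=\psi a$ on
the tubes of $N$ and $\alpha=a$ elsewhere. Apply~(\ref{e cs}) to $D$ and
$\alpha$. On $N$ the integrand vanishes, since $a$ and $Da$ do not involve $dr$
and $\tr(a\wedge a)=0$. On $X$ we have $Da=-a\wedge a$. Hence
$$V(A')-V(D)=\frac16\im\int_X\tr(a\wedge a\wedge a)=O(\e^3).$$

The connections $A$ and $A'$ differ only inside the tubes. The contribution of
one tube to $V(A)-V(A')$ is the value of $V$ on its double, where the positively
oriented half carries $A$ and the other half carries $A'$. By~(\ref{e A}), the
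double consists of two flat solid tori, joined by a negatively oriented region
$T^2\times[0,R]$ with connection
$$d+(H_R+\psi s)\,dw+\psi\,Q\,dt .$$

Replace $Q$ by $xQ$ on both halves, with $x$ going from $1$ to $0$. The solid
tori stay flat. The bundle does not change, because its extension over the core
depends only on $B$. By~(\ref{e cs}), the derivative of $V$ in $x$ is, up to
sign,
$$\im\int\tr(\psi Q\,dt\wedge d\psi\wedge s\,dw)=O(\e^2).$$

So we may take $Q=0$. On the middle region the connection form is now a
combination of $dw$ and $dr$, with coefficients depending only on $r$. This
class of connections is preserved by gauge transformations depending only on
$r$. Within it the integrand of~(\ref{e cs}) vanishes, being a $3$-form in $dw$
and $dr$. We can therefore diagonalize $H_R$ and $B$ at the two ends, and then
replace the connection in between by $d+b(r)\,dw$, where $b(r)$ is a path of
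real diagonal matrices from $\delta$ to $b^i$.

The connection on the double is now diagonal, with $\f=b\,dt$ and
$F_\nabla=i\,db\wedge d\theta$. The solid tori contribute nothing. The middle
region contributes
$$-2\pi\ell_i\int_0^R\tr(b\,b')\,dr=-\pi\ell_i\,c_2(\lambda^i).$$
Since $\e^2=|\lambda|^2/m$, the theorem follows.
\end{proof}

\section{Rigidity and Zariski closure}\label{s rig}

\begin{teo}\label{t rig}
The representation $\rho_\lambda$ is rigid. If $M$ is closed, then
$H^1(M;\Ad\rho_\lambda)=0$.
\end{teo}

\begin{proof}
Let $d_A=D+[a,\cdot\,]$. A solid torus has no second cohomology, so every class
in $H^2_c(M;\Ad\rho_\lambda)$ is represented by a closed form $\Phi$ supported
in $X$. Put
$$\Phi^{(0)}=\Phi,\qquad \Phi^{(n+1)}=\Phi^{(n)}-d_Ah\Phi^{(n)} .$$
These forms are $d_A$-closed, and the coefficients of their boundary values lie
in $[B,\slm]$. By Lemma~\ref{l key} their norms decrease geometrically. So
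$\Phi=d_A\xi$, where $\xi=\sum h\Phi^{(n)}$ has boundary value $q\,dt$ with
$[B,q]=0$. On a tube $B$ has distinct eigenvalues, so $q$ also commutes with
$Q$. Thus $q$ is a parallel section, and $\xi$ extends over $L$.

If $M$ is closed, this shows that $H^2=0$. Then $H^1=0$ by Poincar\'e duality,
and $\rho_\lambda$ is rigid by Weil's criterion.

Suppose that $M$ has cusps. A unipotent representation of a peripheral subgroup
is the holonomy of $d+A_\theta\,d\theta+A_t\,dt$ for a unique pair of commuting
nilpotent matrices. Near $\rho_\lambda$ the matrix $A_\theta$ is a regular
nilpotent, so it is conjugate to $iB$. These pairs therefore form a manifold,
whose tangent vectors are, modulo conjugation, forms $q'dt$. Consequently a
Zariski tangent vector to the boundary-unipotent representations is represented
by a closed $1$-form $\xi'$ equal to some $q'dt$ on each cusp. For $\Phi$ and
$\xi$ as above, $\tr(\xi'\wedge\xi)$ vanishes on the cusps, and Stokes' theorem
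gives $\int\tr(\xi'\wedge\Phi)=0$. By Poincar\'e duality $\xi'$ is exact. So the
Zariski tangent space is the tangent space to the conjugacy class, and this
class is open.
\end{proof}

The Zariski closure is determined by the volume: there is not enough of it in
the other subgroups.

\begin{teo}\label{t zar}
Let $m$ be large and $\lambda\neq0$. If $\lambda$ is not self-dual, then
$\rho_\lambda(\Gamma)$ is Zariski dense in $\PSL(m,\C)$. Otherwise its Zariski
closure is ${\rm PSp}(m,\C)$ for even $m$ and ${\rm SO}(m,\C)$ for odd $m$.
\end{teo}

\begin{proof}
Let $\mathbf G\subset\SL(m,\C)$ be the identity component of the Zariski closure
of the preimage of $\rho_\lambda(\Gamma)$. On a finite cover $M'$ of $M$, the
restriction $\rho$ of $\rho_\lambda$ takes values in the image of $\mathbf G$.
Volumes are multiplicative under covers, and
$c_2(\lambda^i)\leq m|\lambda|+|\lambda|^2$. So Theorem~\ref{t vol} gives
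\begin{equation}\label{e big}
v:=\vol(\rho)/\vol(M')=N_m-O(m^{5/4}).
\end{equation}
In each of the following cases we restrict $\beta$ to a subgroup, and then apply
Lemma~\ref{l vol}(a) and~(\ref{e bbi}) on $M'$.

Suppose that $\mathbf G$ preserves a subspace of dimension $n$, with $0<n<m$. On
its stabilizer, $\beta$ is the sum of the Borel classes of the subspace and of
the quotient. So
$$v\leq N_n+N_{m-n}\leq N_{m-1}=N_m-m(m-1)/2,$$
contradicting~(\ref{e big}). Hence $\mathbf G$ is irreducible, and so semisimple.
If its Lie algebra is not simple, then $\C^m=\C^n\otimes\C^{n'}$ with
$n,n'\geq2$, and
$$v\leq n'N_n+nN_{n'}\leq m(m^2/4+2)/6,$$
again a contradiction. So the Lie algebra is simple.

By Theorem~\ref{t ex}, a power of $\rho_\lambda(\gamma_1)$ gives an element of
$\mathbf G$ with $m$ distinct eigenvalues. Thus all the weights of $\C^m$ have
multiplicity one. Such representations are classified
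in~\cite[Theorem 4.6.3]{Ho}. For $m>56$ they are the standard representations of
the classical groups, the spin and half-spin representations, and the exterior
and symmetric powers of $\C^n$ under $\SL(n,\C)$, with their duals.

If the trace form of $\C^m$ is $J$ times that of the standard representation
$\C^n$, then the same holds for the Borel classes, and $v\leq JN_n$. The values
are as follows:
$$
\begin{array}{lll}
\Lambda^l\C^n,& 2\leq l\leq n-2:& JN_n=m\,l(n-l)(n+1)/6,\\[1mm]
{\rm Sym}^l\C^n,& l\geq2,\ n\geq3:& JN_n=m\,l(n+l)(n-1)/6,\\[1mm]
\text{spin or half-spin},& n\leq2\log_2m+2:& JN_n=mN_n/8 .
\end{array}
$$
In the first two lines $l$ and $n$ are $O(\sqrt m)$. So in all three cases
$v=O(m^{5/2})$, contradicting~(\ref{e big}). There remain
$\pi_m(\SL(2,\C))$, ${\rm Sp}(m,\C)$, ${\rm SO}(m,\C)$ and $\SL(m,\C)$.

Consider once more the numbers
$\ell_i(1+\lambda^i_a-\lambda^i_{a+1})+O(\e)$ from the proof of
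Theorem~\ref{t ex}. In the first group they would be independent of $a$. Then
each $\lambda^i$ would be an arithmetic progression, which the bound on
$|\lambda|$ allows only for $\lambda=0$. In the second and third groups they
would be invariant under $a\mapsto m-a$, so $\lambda$ would be self-dual. This
proves the first assertion.

If $\lambda$ is self-dual, then $a$ takes values in the sum of the $V_j$ with
odd $j$. This is the Lie algebra of the invariant bilinear form, which is
symplectic for even $m$ and symmetric for odd $m$. So $\rho_\lambda$ takes
values in the corresponding group, and by the list above it is dense in it.
\end{proof}

\section{Corollaries}\label{s cor}

Let $\mathcal S_m$ be the finite set of the volumes of the boundary-unipotent
representations $\Gamma\to\PSL(m,\C)$. Let $g_m>0$ be the difference between its
two largest elements. It measures how far the hypothesis of maximal volume in
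the rigidity theorems of~\cite{F,BBI} can be relaxed.

\begin{cor}\label{c gap}
If $\ell$ is the length of a simple closed geodesic of $M$, then
$$g_m\leq\pi\ell\,m+O(1/m).$$
In particular $g_m/N_m=O(m^{-2})$. If $M$ is closed, one can take for $\ell$ the
systole of $M$.
\end{cor}

\begin{proof}
Colour the geodesic with $(1,0,\dots,0)$ and apply Theorem~\ref{t vol}. A
shortest closed geodesic of a closed hyperbolic manifold is simple.
\end{proof}

More generally, the lengths of all simple closed geodesics appear at the top of
$\mathcal S_m$.

\begin{cor}
Let $\ell_1,\dots,\ell_k$ be the lengths of disjoint simple closed geodesics,
and let $n_1,\dots,n_k$ be positive integers. For all large $m$ there is a
rigid, Zariski dense, boundary-unipotent representation
$\rho_m:\Gamma\to\PSL(m,\C)$, and these can be chosen so that
$$\lim_{m\to\infty}\frac{N_m\vol(M)-\vol(\rho_m)}{\pi m}=\sum_in_i\ell_i .$$
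\end{cor}

\begin{proof}
Take $\lambda^i=(n_i,0,\dots,0)$, for which $c_2(\lambda^i)=n_im+O(n_i^2)$, and
apply Theorems~\ref{t vol}, \ref{t rig} and~\ref{t zar}.
\end{proof}

\begin{cor}
There is $c'>0$ such that, for all large $m$, the group $\Gamma$ has at least
$\exp(c'm^{1/8})$ conjugacy classes of rigid, Zariski dense, boundary-unipotent
representations into $\PSL(m,\C)$ whose volume is $N_m\vol(M)-O(m^{5/4})$.
\end{cor}

\begin{proof}
Colour one geodesic with the partitions of $n=\lfloor c\,m^{1/4}\rfloor$,
completed with zeros. These colourings are not self-dual, and for large $n$
there are more than $e^{\sqrt n}$ of them.
\end{proof}

\begin{rem}
Corollary~\ref{c gap} is only an upper bound. For closed $M$ it suggests that
$g_m/\pi m$ converges to the systole, so that the two largest volumes would
determine both $\vol(M)$ and the length of the shortest geodesic. This would
require a converse to Theorem~\ref{t ex}, which we leave open.
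\end{rem}

\end{document}
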